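\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{Failure of Boundary Amenability for Groups of Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\re}{\mathop{\mathrm{Re}}\nolimits}
\newcommand{\id}{\mathrm{id}}
\begin{document}
\begin{abstract}
We write down two permutations of $\Z^\N$ and prove that the group they
generate has no coarse embedding into a Hilbert space.
In particular, this group is not exact.
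The construction is explicit and uses neither small cancellation nor
random choices.
The group acts faithfully on the interval by $C^\infty$ diffeomorphisms.
Hence the diffeomorphism group of the circle, or of any manifold of positive
dimension, is not exact.
\end{abstract}
\maketitle

\section{Introduction}
Boundary amenability, also called \emph{exactness}, asks for an amenable action
of a discrete group on some compact space \cite{hr}\cite{exact}.
It is inherited by subgroups. A finitely generated group which has it
admits a \emph{coarse embedding} into a Hilbert space \cite{hr}\cite{yu}.
This is a map $f$ such that
\begin{equation}\label{eq:coarse}
\kappa_-(|g|)\le\|f(xg)-f(x)\|\le\kappa_+(|g|)
\end{equation}
for all $x$ and $g$, where $|g|$ is the word length,
$\kappa_\pm\colon[0,\infty)\to[0,\infty)$, and $\kappa_-$ tends to infinity.
The groups known to be exact include hyperbolic groups \cite{adams},
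groups hyperbolic relative to exact subgroups \cite{relhyp},
linear groups \cite{ghw}, mapping class groups \cite{hamenstadt}\cite{kida}
and $\mathrm{Out}(F_n)$ \cite{bgh}.

Non-exact groups are much harder to find.
The first were constructed by Gromov \cite{gromov} (see also \cite{ad}),
and a second construction is due to Osajda \cite{osajda}.
In both, a sequence of finite graphs is labelled by the probabilistic method
and then placed in a group by graphical small cancellation.
The further examples known to us, such as \cite{sapir}\cite{osajdarf}\cite{at2},
rest on these two; see also the introduction of \cite{bcgo}.
In his ICM address \cite{icm}, Ozawa listed groups of homeomorphisms and of
diffeomorphisms of the circle among the groups whose exactness was unknown.
We answer this question by a construction of a different kind.

Let $\e(l)=(-1)^{\sum_i l_il_{i+1}}$ be the Rudin--Shapiro sequence,
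where the $l_i$ are the binary digits of $l\geq0$.
For $j\geq1$, put $L_j=2^{j+2}$ and $N_j=L_j^3$, and define
$\rho_j\colon\Z\to\Z$ by
\[
\rho_j\bigl(9(l-2N_j)+3i+1\bigr)=\e(l)L_j^{\,i}
\qquad(0\le l<4N_j,\quad i=0,1,2)
\]
and $\rho_j=0$ elsewhere. Thus $\rho_j(y)\neq0$ exactly when
$y\equiv1\pmod 3$ and $|y|<18N_j$.
Let $X=\Z^\N$ be the set of integer sequences $\zeta=(\zeta_1,\zeta_2,\ldots)$,
with unit vectors $e_1,e_2,\ldots$.
We define two permutations of $X$ by $t(\zeta)=\zeta+e_1$ and
\[
s(0)=0,\qquad
s(\zeta)=\zeta+\rho_j(\zeta_j)e_{j+1}
\quad\mbox{if $\zeta_j$ is the first non-zero coordinate of $\zeta$.}
\]
Let $\G$ be the group generated by $s$ and $t$.

\begin{thm}\label{thm}
The group $\G$ does not coarsely embed into a Hilbert space.
In particular, it is not exact.
\end{thm}

\begin{thm}\label{thm:smooth}
The group $\G$ is isomorphic to a group of compactly supported
$C^\infty$ diffeomorphisms of the interval $(0,1)$.
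\end{thm}

A manifold of dimension $d\geq2$ has an open subset diffeomorphic to
$S^{d-1}\times(0,1)$, and $\G$ acts on the second factor.
So we obtain the following.

\begin{cor}
Let $M$ be a smooth manifold of positive dimension, for instance the circle.
Then the group of compactly supported $C^\infty$ diffeomorphisms of $M$
has a two-generator subgroup which does not coarsely embed into a Hilbert space.
In particular, it is not exact as a discrete group.
\end{cor}

The generator $s$ is a directed automorphism of a rooted tree, in the tradition
of Grigorchuk \cite{grigorchuk}.
Groups generated by bounded automata are amenable \cite{bkn}, and recurrence
of Schreier graphs is the mechanism behind this \cite{jns}.
Brieussel \cite{brieussel} showed that directed groups can be non-amenable
when the valency is unbounded. Accordingly, the growth of $N_j$ is essential here.
We prove Theorem~\ref{thm} by deleting two thirds of the $s$-edges, according to
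the residue modulo $3$ of one distant coordinate.
What remains carries an invariant mean, and still satisfies a Poincar\'e
inequality whose constant does not depend on the chosen coordinate.
The use of relative Poincar\'e inequalities as obstructions follows
Arzhantseva and Tessera \cite{at1}.
Our induction on the level is inspired by the resistance estimates
of Amir and Vir\'ag \cite{av} and by the expanders in iterated wreath products
of Rozenman, Shalev and Wigderson \cite{rsw}.
Apart from the amenability of solvable groups and the spectral theorem,
the only outside input is the Rudin--Shapiro inequality \cite{rudin}:
\begin{equation}\label{eq:rs}
\Bigl|\sum_{0\le l<2^m}\e(l)z^l\Bigr|^2\le2^{m+1}
\qquad(|z|=1,\ m\geq0).
\end{equation}

The example has some further properties.
It is bi-orderable and residually solvable, so it lies in the multiplicative
group of a division ring. This should be compared with \cite{ghw}.
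A variant of it is residually a finite $3$-group.
Our method does not decide whether Thompson's group $F$ is exact.

\section{Directed Automorphisms}
This section contains the algebraic facts we need and the construction of
the invariant mean.

For a word $u\in\Z^j$, let $[u]\subset X$ be the set of sequences which begin
with $u$. We identify $u$ with the sequence $(u,0,0,\ldots)$ when convenient,
so that $\Z^j\subset\Z^{j+1}\subset X$.
Let $G$ be the group of all permutations $x$ of $X$ of the form
\[
x(\zeta)_j=\zeta_j+x_j(\zeta_1,\ldots,\zeta_{j-1})\qquad(j\geq1),
\]
with arbitrary functions $x_j\colon\Z^{j-1}\to\Z$.
Let $G_n$ be the subgroup where $x_j=0$ for $j>n$.
It is an iterated wreath product of $n$ copies of $\Z$, and hence is solvable.
Replacing $x_j$ by $0$ for $j>n$ gives a homomorphism $G\to G_n$,
which we call \emph{truncation}.

For $\eta\in X$, define $s_\eta\in G$ by $s_\eta(\eta)=\eta$ and
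\[
s_\eta(\zeta)=\zeta+\rho_j(\zeta_j-\eta_j)e_{j+1}
\quad\mbox{if $\zeta$ and $\eta$ first differ in the $j$-th coordinate.}
\]
Thus $s=s_0$, and $s_{\eta+v}(\zeta+v)=s_\eta(\zeta)+v$ for every $v\in X$.

\begin{lem}\label{lem:rel}
Suppose that $\eta,\zeta\in X$ first differ in the $j$-th coordinate and that
$\zeta_j-\eta_j\equiv0$ or $1\pmod 3$. Put $v=\rho_j(\zeta_j-\eta_j)e_{j+1}$.
Then
\[
s_\zeta(\eta)=\eta\quad\mbox{ and }\quad
s_\eta^{\pm1}s_\zeta s_\eta^{\mp1}=s_{\zeta\pm v}.
\]
Moreover, the elements $s_\eta$ with $\eta$ finitely supported
belong to $\G$ and are pairwise distinct.
\end{lem}
\begin{proof}
We have $\rho_j(\eta_j-\zeta_j)=0$, which gives the first identity.
Let $u$ be the common initial word of length $j-1$.
The permutations $s_\eta$, $s_\zeta$ and $s_{\zeta\pm v}$ preserve
$X\setminus[u]$ and every $[uy]$. We check the second identity on each piece.
On $X\setminus[u]$, they all coincide.
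On $[uy]$ with $y\neq\eta_j,\zeta_j$, they are translations and
$s_\zeta=s_{\zeta\pm v}$.
On $[u\eta_j]$, both $s_\zeta$ and $s_{\zeta\pm v}$ are trivial.
On $[u\zeta_j]$, the map $s_\eta$ is the translation by $v$.
The identity follows in all four cases.

We have $s_y=t^yst^{-y}\in\G$ for $y\in\Z$.
Suppose that $s_\zeta\in\G$ for all $\zeta\in\Z^j$.
Since $\rho_j(1)=\pm1$, conjugating $s_\zeta$ by the powers of $s_{\zeta-e_j}$
gives $s_{\zeta+we_{j+1}}$ for all $w\in\Z$. This proves membership in $\G$.
Finally, let $\eta$ and $\zeta$ be arbitrary sequences which first differ in the
$j$-th coordinate, after the common word $u$.
On $[uy]$, the maps $s_\eta$ and $s_\zeta$ change the $(j+1)$-th coordinate by
$\rho_j(y-\eta_j)$ and $\rho_j(y-\zeta_j)$, respectively.
These functions of $y$ are different, because $\rho_j$ is non-zero and
finitely supported.
\end{proof}

From now on, we fix $k\geq1$ and put $n=k+1$.
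Let $A\subset G$ consist of the elements which preserve every $[v]$,
$v\in\Z^n$, and act on it
\begin{itemize}
\item as a power of $s_v$, if $v_n\equiv0\pmod3$;
\item as a translation by a multiple of $e_{n+1}$, if $v_n\equiv1\pmod3$;
\item trivially, if $v_n\equiv2\pmod3$.
\end{itemize}
This is an abelian group. We set $\Omega=AG_n\subset G$.
Every element of $\Omega$ is uniquely a product $ax$ with $a\in A$ and $x\in G_n$.
For $\eta\in\Z^k$, we set
\[
U_\eta=\{x\in\Omega : x(\eta)_n\equiv0\pmod3\},\qquad
xS_\eta=\begin{cases}xs_\eta&\mbox{if }x\in U_\eta,\\
x&\mbox{if }x\in\Omega\setminus U_\eta.\end{cases}
\]
Permutations of $\Omega$ will always act on the right.

\begin{lem}\label{lem:mean}
Each $S_\eta$, $\eta\in\Z^k$, is a permutation of $\Omega$ which preserves
$U_\eta$. There is a mean $m$ on $\Omega$ which is invariant under all
$S_\eta$, and for which the sets $U_\eta$ are independent with $m(U_\eta)=1/3$.
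\end{lem}
\begin{proof}
Let $\bar s_\eta\in G_n$ be the truncation of $s_\eta$, and let $c_\eta$ be equal
to $s_\eta$ on $[\eta]$ and trivial elsewhere.
Outside $[\eta]$ the map $s_\eta$ changes only the first $n$ coordinates,
and on $[\eta]$ it changes none of them.
Hence $s_\eta=c_\eta\bar s_\eta=\bar s_\eta c_\eta$.
The map $c_\eta$ acts on $[\eta0]$ as $s_{\eta0}$, and on $[\eta y]$, $y\neq0$,
as the translation by $\rho_n(y)e_{n+1}$.

Let $x\in G_n\cap U_\eta$. Then $x$ maps $[\eta y]$ onto a set $[v]$ with
$v_n\equiv y\pmod3$, and does not change the coordinates after the $n$-th.
Since $\rho_n(y)=0$ unless $y\equiv1\pmod3$, we get $xc_\eta x^{-1}\in A$.
For $a\in A$, we have
\begin{equation}\label{eq:skew}
ax\,s_\eta^{\pm1}=a\,(xc_\eta^{\pm1}x^{-1})\cdot x\bar s_\eta^{\pm1}\in\Omega.
\end{equation}
As $U_\eta=A(G_n\cap U_\eta)$ and $s_\eta(\eta)=\eta$,
this shows that $U_\eta s_\eta=U_\eta$.

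Choose right invariant means $m_A$ on $A$ and $m_n$ on $G_n$, and put
\[
m(\varphi)=m_n\bigl(x\mapsto m_A(a\mapsto\varphi(ax))\bigr).
\]
The inner mean absorbs the factor $xc_\eta^{\pm1}x^{-1}$ in \eqref{eq:skew}.
The set $G_n\cap U_\eta$ is invariant under right multiplication by $\bar s_\eta$.
Hence $m$ is $S_\eta$-invariant.
Finally, consider the element of $G_n$ which adds $e_n$ on $[\eta]$
and is trivial elsewhere.
Right multiplication by it adds $1$ to $x(\eta)_n$ and does not change
$x(\zeta)_n$ for $\zeta\in\Z^k\setminus\{\eta\}$.
So the residues of the numbers $x(\eta)_n$ modulo $3$ are independent and
uniformly distributed with respect to $m_n$.
\end{proof}

\begin{lem}\label{lem:perm}
Let $\eta,\zeta\in\Z^k$, $j<k$ and $v$ be as in Lemma~\ref{lem:rel}.
Then $S_\zeta$ preserves $U_\eta$. For $x\in U_\eta$, we have
\[
xS_\eta^{\pm1}\in U_\zeta\iff x\in U_{\zeta\pm v},
\quad\mbox{ and }\quad
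xS_\eta^{\pm1}S_\zeta S_\eta^{\mp1}=xS_{\zeta\pm v}.
\]
If $v=0$, then $S_\eta$ preserves $U_\zeta$ and commutes with $S_\zeta$.
\end{lem}
\begin{proof}
The first claim holds because $s_\zeta(\eta)=\eta$.
The equivalence holds because $s_\eta^{\pm1}(\zeta)=\zeta\pm v$.
Together with Lemma~\ref{lem:rel}, they give the conjugation formula.
The last claim follows, since $S_\eta$ is trivial outside $U_\eta$.
\end{proof}

\section{A Poincar\'e Inequality}
Let $\KK$ be a Hilbert space.
We denote by $\HH$ the Hausdorff completion of the space of bounded functions
$\xi\colon\Omega\to\KK$ for the seminorm $\|\xi\|^2=m(\|\xi(\,\cdot\,)\|^2)$.
A subset $V\subset\Omega$ defines a projection $1_V$ on $\HH$.
The $m$-preserving permutations of $\Omega$ have a unitary representation on $\HH$,
given by $(\pi(g)\xi)(x)=\xi(xg)$.
If $g$ and $h$ agree on $V$, then $1_V\pi(g)=1_V\pi(h)$.

Let $u$ be a word of length less than $k$, possibly empty.
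Letting $\eta$ range over the elements of $\Z^k$ which begin with $u$,
we denote by $\Lambda_u$ the group generated by the $S_\eta$, and by $\BB_u$ the
Boolean algebra generated by the $U_\eta$.
Let $\MM_u$ be the von Neumann algebra generated by $\pi(\Lambda_u)$ and
the projections $1_V$, $V\in\BB_u$.

\begin{defn}
A \emph{$u$-cocycle} is a map $b\colon\Lambda_u\to\HH$ such that
$b(gh)=b(g)+\pi(g)b(h)$, and such that $1_Vb(g)=1_Vb(h)$ whenever
$g$ and $h$ agree on $V\in\BB_u$.
\end{defn}

If $b$ is a $u$-cocycle, then so are $g\mapsto b(g)-(1-\pi(g))\xi$ for $\xi\in\HH$,
and $Pb$ for $P\in\MM_u'$.
The restriction of $b$ to $\Lambda_{uy}$ is a $uy$-cocycle.
We note that
\begin{equation}\label{eq:comm}
1_V(1-\pi(g))b(h)=1_V(1-\pi(h))b(g)
\quad\mbox{if $gh$ and $hg$ agree on $V\in\BB_u$.}
\end{equation}

Let $I_j=\{0,2,4,\ldots,18N_j-2\}$.
For $r\in\Z/9\Z$, let $I_j^r$ be the set of elements of $I_j$
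which are congruent to $r$ modulo $9$. It has $N_j$ elements.
We write $\E$ for the average over a finite set.
The \emph{energy} of a $u$-cocycle $b$, where $u\in\Z^{j-1}$, is
\[
D_u(b)=\E_{y\in I_j}\|b(S_{uy})\|^2.
\]
For $y\in I_j^r$, let $R_{uy}\in\BB_u$ be the set of $x\in\Omega$ such that,
for each $i=0,1,2$, the point $x$ lies in at least $N_j/6$ of the sets
$U_{uz}$, $z\in I_j^{r-3i-1}$.
By Lemma~\ref{lem:mean} and Chebyshev's inequality,
\begin{equation}\label{eq:rich}
m(\Omega\setminus R_{uy})\le24/N_j.
\end{equation}

The next lemma passes from one level to the next.
Its point is that the quantity $H$ which is paid in (i) is recovered in (ii).

\begin{lem}\label{lem:step}
There is a universal constant $C\geq1$ with the following property.
Let $1\le j<k$ and $u\in\Z^{j-1}$, and let $b$ be a $u$-cocycle of energy $D$.
Then there are a number $H\in[0,D]$ and $uy$-cocycles $b_y$, $y\in I_j$,
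such that
\begin{enumerate}
\item[(i)] $\|1_{R_{uy}\cap V}\,b(h)\|^2\le\|1_Vb_y(h)\|^2+C(H+D/N_j)$
for all $y\in I_j$, $h\in\Lambda_{uy}$ and $V\in\BB_{uy}$;
\item[(ii)] $\E_{y\in I_j}D_{uy}(b_y)\le D-H+CL_j^{-1/2}D$.
\end{enumerate}
\end{lem}
\begin{proof}
We drop the index $j$ from $I_j$, $I_j^r$, $L_j$, $N_j$ and $\rho_j$.
We abbreviate $S_y=S_{uy}$, $S_{y,w}=S_{uyw}$, $U_y=U_{uy}$ and $p_y=1_{U_y}$,
so that $S_{y,0}=S_y$.
The letter $r$ always denotes the class of $y$ modulo $9$, and $\lesssim$ means
inequality up to a universal constant.
Lemma~\ref{lem:perm} gives the following two facts.

\smallskip
(A) If $y\neq y'$ are congruent modulo $3$, then $\Lambda_{uy}$ commutes with
$\Lambda_{uy'}$, and $\MM_{uy}$ commutes with $\MM_{uy'}$.
Hence, for each $c$, the operators $\pi(S_y)$ and $p_y$ with $y\equiv c\pmod3$
generate an abelian von Neumann algebra $\ZZ_c$.

(B) If $y-z\equiv1\pmod3$, then $U_z$ is $\Lambda_{uy}$-invariant,
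$p_z\in\MM_{uy}'$, and
\[
S_z^{\pm1}S_{y,w}S_z^{\mp1}=S_{y,w\pm\rho(y-z)}\quad\mbox{on }U_z.
\]
Suppose also that $z'\equiv z\pmod3$, and that $g=S_z^aS_{z'}^{a'}$ with $a,a'=\pm1$
and $a\rho(y-z)+a'\rho(y-z')=0$.
Then, on the invariant set $U_z\cap U_{z'}$, the permutation $g$ commutes with
$\Lambda_{uy}$ and preserves the sets in $\BB_{uy}$.
In particular, $p_zp_{z'}\pi(g)\in\MM_{uy}'$.

\smallskip
\noindent\emph{Step 1. Subtracting a coboundary.}
We define positive operators in $\ZZ_r$ by
\[
\Delta^r=\frac1N\sum_{y'\in I^r}\bigl(1-\re\pi(S_{y'})\bigr)
\quad\mbox{ and }\quad
\Delta_y=\Delta^r-\frac1N\bigl(1-\re\pi(S_y)\bigr).
\]
Then $0\le\Delta^r-\Delta_y\le2/N$, and $\Delta_y\in\MM_{uy}'$ by (A).
By averaging over $\theta$, we find $\theta\in[1/30,1/20]$ such that
\[
\E_{y\in I}\|\chi_{[\theta,\theta+2/N)}(\Delta^r)b(S_y)\|^2\le120D/N.
\]
We set
\[
F^r=\chi_{[\theta+2/N,\infty)}(\Delta^r),\qquad
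F_y=\chi_{[\theta,\infty)}(\Delta_y),\qquad
H=\E_{y\in I}\|F^rb(S_y)\|^2.
\]
Note that $H\le D$ and $F^r\le F_y\le\chi_{[\theta,\infty)}(\Delta^r)$.

Let $h\in\Lambda_{uy}$. Summing \eqref{eq:comm} over $g=S_{y'}^{\pm1}$,
$y'\in I^r\setminus\{y\}$, we obtain
\[
\Delta_yb(h)=(1-\pi(h))\gamma_y,\qquad
\gamma_y=\frac1{2N}\sum_{y'\in I^r\setminus\{y\}}\bigl(b(S_{y'})+b(S_{y'}^{-1})\bigr).
\]
Thus $F_yb(h)=(1-\pi(h))\Delta_y^{-1}F_y\gamma_y$.
Since $b(g^{-1})=-\pi(g^{-1})b(g)$ and $F_y$ commutes with $\pi(S_{y'})$,
it follows that
\begin{equation}\label{eq:own}
\|F_yb(h)\|^2\lesssim\E_{y'\in I^r}\|F_yb(S_{y'})\|^2\lesssim H+D/N.
\end{equation}
Now make the same computation with $h=S_y$ and the sum over all $y'\in I^r$.
It yields a vector $\xi^r=F^r\xi^r$, depending only on $r$, such that
$\|\xi^r\|^2\lesssim H$ and $F^rb(S_y)=(1-\pi(S_y))\xi^r$ for all $y\in I^r$.
We define a $u$-cocycle by
\[
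b^r(g)=b(g)-(1-\pi(g))\xi^r.
\]
Then $b^r(S_y)=(1-F^r)b(S_y)$, and so
\begin{equation}\label{eq:gain}
\E_{y\in I}\|b^r(S_y)\|^2=D-H.
\end{equation}
Since $F_y\xi^r=\xi^r$ and $F_y\in\MM_{uy}'$, we have
\begin{equation}\label{eq:low}
(1-F_y)b(h)=(1-F_y)b^r(h)\qquad(h\in\Lambda_{uy}).
\end{equation}
Finally, $\|b^r(g)-b(g)\|^2\lesssim H$ for all $g$.
Hence, for every class $q$ modulo $9$,
\begin{equation}\label{eq:other}
\E_{z\in I^q}\|b^r(S_z)\|^2\lesssim D
\quad\mbox{ and }\quad
\E_{z\in I^q}\|F^qb^r(S_z)\|^2\lesssim H.
\end{equation}

\smallskip
\noindent\emph{Step 2. Definition of $b_y$ and proof of (i).}
Fix $y\in I^r$. Let $i\in\{0,1,2\}$ and $q=r-3i-1$.
For $z\in I^q$, we have $\rho(y-z)=\e_{yz}L^i$ with $\e_{yz}=\pm1$.
We put $g_z=S_z^{\e_{yz}}$ and
\[
\mu_i=\frac1N\sum_{z\in I^q}p_z,\qquad
\Pi_i=\frac1N\sum_{z\in I^q}p_z\pi(g_z).
\]
For all three values of $i$, these operators lie in the abelian algebra $\ZZ_{r-1}$.
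By (B), both $\mu_i$ and $\Pi_i^*\Pi_i$ lie in $\MM_{uy}'$. We set
\[
P_i=\chi_{[1/100,\infty)}(\Pi_i^*\Pi_i),\qquad P=P_0P_1P_2,\qquad
b_y=Pb^r|_{\Lambda_{uy}}.
\]
Then $b_y$ is a $uy$-cocycle.

The projection $Q_i=1_{R_{uy}}(1-P_i)$ lies in $\ZZ_{r-1}\cap\MM_{uy}'$.
On its range, $\mu_i\geq1/6$ and $|\Pi_i|\le1/10$, so that
\[
\mu_i^2-\Pi_i^*\Pi_i\geq\frac1{60}
\quad\mbox{ and }\quad
\Delta^q=\mu_i-\re\Pi_i\geq\frac1{15}.
\]
Since $N\geq512$, we have $\theta+2/N\le1/15$, and hence $Q_i\le F^q$.
Let $h\in\Lambda_{uy}$. By (B), we may apply \eqref{eq:comm} to
$g=g_z^{-1}g_{z'}$ and the set $U_z\cap U_{z'}$. Averaging over $z,z'\in I^q$ gives
\[
(\mu_i^2-\Pi_i^*\Pi_i)\,b^r(h)=(1-\pi(h))\gamma,\qquad
\gamma=\frac1{N^2}\sum_{z,z'\in I^q}p_zp_{z'}b^r(g_z^{-1}g_{z'}).
\]
As $Q_i$ commutes with $\pi(h)$, $p_z$ and $\pi(g_z)$, we obtain from
\eqref{eq:other} that
\begin{equation}\label{eq:high}
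\|Q_ib^r(h)\|^2\lesssim\|Q_i\gamma\|^2
\lesssim\E_{z\in I^q}\|F^qb^r(S_z)\|^2\lesssim H.
\end{equation}

Let $V\in\BB_{uy}$ and $W=1_{R_{uy}\cap V}$.
By (A) and (B), the projection $W$ commutes with $F_y$ and with $P$.
Using \eqref{eq:low}, we have
\begin{align*}
\|Wb(h)\|^2
&=\|WF_yb(h)\|^2+\|W(1-F_y)b^r(h)\|^2\\
&\le\|F_yb(h)\|^2+\|W(1-P)b^r(h)\|^2+\|WPb^r(h)\|^2\\
&\le\|F_yb(h)\|^2+\sum_{i=0}^2\|Q_ib^r(h)\|^2+\|1_Vb_y(h)\|^2.
\end{align*}
Together with \eqref{eq:own} and \eqref{eq:high}, this proves (i).

\smallskip
\noindent\emph{Step 3. Proof of (ii).}
We keep the notation of Step 2, and put $v=L^i$.
For $w\in\Z$ and $z\in I^q$, the permutations
$g_z^{\pm1}S_{y,w\mp v}g_z^{\mp1}$ agree with $S_{y,w}$ on $U_z$, by (B).
Also $b^r(g_z^{\pm1})=p_zb^r(g_z^{\pm1})$, because $g_z$ is trivial outside $U_z$.
Hence the cocycle identity gives
\[
p_zb^r(S_{y,w})=(1-\pi(S_{y,w}))\,b^r(g_z^{\pm1})
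+p_z\pi(g_z^{\pm1})\,b^r(S_{y,w\mp v}).
\]
We subtract one of these two equations from the other and average over $z$.
The result is
\begin{equation}\label{eq:key}
\Pi_i^*\,b^r(S_{y,w+v})-\Pi_i\,b^r(S_{y,w-v})=(1-\pi(S_{y,w}))\,\delta_{y,i},
\end{equation}
where
\[
\delta_{y,i}=\frac1N\sum_{z\in I^q}\e_{yz}\bigl(b^r(S_z)-b^r(S_z^{-1})\bigr).
\]
The operator $T=|\Pi_i|^{-1}P$ has norm at most $10$.
Since $\Pi_i$ is normal and commutes with $P$, both $T\Pi_i$ and $T\Pi_i^*$
are partial isometries with support $P$.
Applying $T$ to \eqref{eq:key}, we get
\[
\|b_y(S_{y,w+v})\|\le\|b_y(S_{y,w-v})\|+20\|\delta_{y,i}\|.
\]
Every element of $I_{j+1}$ is of the form $2(w_0+w_1L+w_2L^2)$
with $0\le w_i<72L$. Therefore,
\begin{equation}\label{eq:chain}
\|b_y(S_{y,w})\|\le\|b^r(S_y)\|+1440L\sum_{i=0}^2\|\delta_{y,i}\|
\qquad(w\in I_{j+1}).
\end{equation}

The matrix $(\e_{yz})_{y\in I^r,\,z\in I^q}$ is a submatrix of the
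convolution operator on $\ell_2(\Z)$ whose symbol is a monomial times
$\sum_{l<4N}\e(l)\lambda^{9l}$, $|\lambda|=1$.
By \eqref{eq:rs}, its norm is at most $\sqrt{8N}$.
The vectors $b^r(S_z)-b^r(S_z^{-1})$ are the same for all $y\in I^r$.
Hence, by \eqref{eq:other},
\[
\E_{y\in I^r}\|\delta_{y,i}\|^2\le\frac{32}{N}\E_{z\in I^q}\|b^r(S_z)\|^2
\lesssim\frac DN.
\]
Since $N=L^3$, Minkowski's inequality, \eqref{eq:gain} and \eqref{eq:chain} imply
\[
\Bigl(\E_{y\in I}D_{uy}(b_y)\Bigr)^{1/2}\le(D-H)^{1/2}+C'L^{-1/2}D^{1/2}
\]
for a universal constant $C'$. Squaring gives (ii).
\end{proof}

For $\eta\in I_1\times\cdots\times I_k$ and $1\le j\le k$, we put
\[
R(\eta,j)=\bigcap_{j\le l<k}R_{\eta_1\cdots\eta_l},
\]
with $R(\eta,k)=\Omega$. This set belongs to $\BB_{\eta_1\cdots\eta_{j-1}}$.

\begin{prop}\label{prop:poincare}
There is a constant $K$, independent of $k$, such that every
$\emptyset$-cocycle $b$ satisfies
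\[
\E_{\eta\in I_1\times\cdots\times I_k}\|1_{R(\eta,1)}b(S_\eta)\|^2
\le K\E_{y\in I_1}\|b(S_y)\|^2.
\]
\end{prop}
\begin{proof}
For $u\in I_1\times\cdots\times I_{j-1}$ and a $u$-cocycle $b$, we set
\[
\Phi_u(b)=\E_{\eta\in\{u\}\times I_j\times\cdots\times I_k}
\|1_{R(\eta,j)}b(S_\eta)\|^2.
\]
Let $K_j=C\prod_{j\le l<k}(1+2CL_l^{-1/2})$, with $C$ as in Lemma~\ref{lem:step}.
We show by downward induction on $j$ that $\Phi_u(b)\le K_jD_u(b)$.
For $j=k$, we have $\Phi_u(b)=D_u(b)$.
For $j<k$, we apply Lemma~\ref{lem:step} with $y=\eta_j$, $h=S_\eta$ and
$V=R(\eta,j+1)$. Since $K_{j+1}\geq C\geq1$, we obtain
\begin{align*}
\Phi_u(b)&\le\E_{y\in I_j}\Phi_{uy}(b_y)+C(H+D/N_j)\\
&\le K_{j+1}\bigl(D-H+CL_j^{-1/2}D\bigr)+C(H+D/N_j)\le K_jD.
\end{align*}
As $\sum_lL_l^{-1/2}<\infty$, we may take $K=C\prod_{l\geq1}(1+2CL_l^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Suppose that $f\colon\G\to\KK$ satisfies \eqref{eq:coarse}.
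We choose a representative $x_0$ for each coset $x_0\G$ in $G$ and
extend $f$ to $G$ by $f(x_0g)=f(g)$.
Then \eqref{eq:coarse} holds for all $x\in G$ and $g\in\G$.

Let $k$ be arbitrary. For $h\in\Lambda_\emptyset$, the function
$b(h)\colon x\mapsto f(xh)-f(x)$ is bounded on $\Omega$,
since every $s_\eta$, $\eta\in\Z^k$, belongs to $\G$.
This defines an $\emptyset$-cocycle. By \eqref{eq:rich}, we have
\[
m\bigl(U_\eta\cap R(\eta,1)\bigr)\geq\frac13-\sum_{j\geq1}\frac{24}{N_j}\geq\frac14.
\]
On $U_\eta$, we have $b(S_\eta)(x)=f(xs_\eta)-f(x)$.
Thus Proposition~\ref{prop:poincare} yields
\[
\frac14\E_{\eta\in I_1\times\cdots\times I_k}\kappa_-(|s_\eta|)^2
\le K\max_{y\in I_1}\kappa_+(|s_y|)^2.
\]
The right hand side does not depend on $k$.
The elements $s_\eta$ are pairwise distinct by Lemma~\ref{lem:rel},
and balls in $\G$ are finite.
So the left hand side tends to infinity with $k$, which is a contradiction.
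\end{proof}

\section{Applications}
Let $\tau_j\in G$ add $e_j$ to the sequences whose first $j-1$ coordinates
vanish, and fix all other sequences.
The group $W_n=\langle\tau_1,\ldots,\tau_n\rangle\subset G_n$ is the iterated
restricted wreath product of $n$ copies of $\Z$.
We have $t=\tau_1$, and the truncation of $s$ to $G_n$ is
\begin{equation}\label{eq:trunc}
\prod_{j<n}\ \prod_{y\in\Z}\tau_j^{\,y}\,\tau_{j+1}^{\rho_j(y)}\,\tau_j^{-y}\in W_n.
\end{equation}
The factors commute, and only finitely many of them are non-trivial.
We will use the standard realization of $W_n$ by diffeomorphisms with
nested supports.

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
We choose open intervals $J_1=(1/3,2/3)\supset J_2\supset\cdots$ and
diffeomorphisms $t_j$ of $[0,1]$ inductively.
Given $J_j$, let $t_j$ be the time-$\delta_j$ map, with $\delta_j>0$, of a smooth
vector field which is positive on $J_j$ and zero elsewhere.
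Then let $J_{j+1}$ be the open interval between a point of $J_j$ and its
image under $t_j$. The intervals $t_j^y(J_{j+1})$, $y\in\Z$, are pairwise disjoint.
We set
\[
\sigma_j=\prod_{y\in\Z}t_j^{\,y}\,t_{j+1}^{\rho_j(y)}\,t_j^{-y}.
\]
This is a finite product, and it is trivial outside $J_j\setminus J_{j+1}$.
Once $t_j$ has been fixed, we choose $\delta_{j+1}$ so small that
$\|\sigma_j-\id\|_{C^j}\le2^{-j-1}$.
The $\sigma_j$ move disjoint sets of points, so
$\sigma_1\cdots\sigma_n=\id+\sum_{j\le n}(\sigma_j-\id)$.
This converges in the $C^\infty$ topology to a map $\sigma$ with $\sigma'\geq1/2$.
Thus $\sigma$ is a $C^\infty$ diffeomorphism which is trivial outside $J_1$.
We claim that $s\mapsto\sigma$, $t\mapsto t_1$ defines an isomorphism from $\G$
onto $\langle\sigma,t_1\rangle$.

The conjugates of $\langle t_{j+1},\ldots,t_n\rangle$ by the powers of $t_j$
move disjoint sets of points. Hence
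$\langle t_j,\ldots,t_n\rangle=\langle t_{j+1},\ldots,t_n\rangle\wr\langle t_j\rangle$,
and $\tau_j\mapsto t_j$ defines an isomorphism
$W_n\to\langle t_1,\ldots,t_n\rangle$.
It sends the element \eqref{eq:trunc} to $\sigma_1\cdots\sigma_{n-1}$.
If a word $\omega$ satisfies $\omega(s,t)=1$, then
$\omega(\sigma_1\cdots\sigma_{n-1},t_1)=\id$ for all $n$,
and hence $\omega(\sigma,t_1)=\id$.

Conversely, suppose that $\omega(s,t)\neq1$.
Then $\omega(s,t)$ moves $[v]$ for some $n$ and some $v\in\Z^n$.
The intervals $J_v=t_1^{v_1}\cdots t_n^{v_n}(J_{n+1})$, $v\in\Z^n$,
are pairwise disjoint.
For $j\le n$, the map $t_j$ permutes them in the same way as $\tau_j$ permutes the
sets $[v]$. For $j\geq n$, the map $\sigma_j$ preserves each of them.
So $\sigma$ and $t_1$ permute the $J_v$ as $s$ and $t$ permute the $[v]$,
and $\omega(\sigma,t_1)\neq\id$.
\end{proof}

\begin{cor}
The non-exact group $\G$ is residually solvable and bi-orderable.
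It embeds into the multiplicative group of a division ring.
\end{cor}
\begin{proof}
By \eqref{eq:trunc}, the truncations embed $\G$ into $\prod_nW_n$.
Each $W_n$ is solvable. It is also bi-orderable, since restricted wreath products
of bi-orderable groups are bi-orderable.
The lexicographic order on the product gives a bi-order on $\G$.
The last assertion is the theorem of Mal'cev and Neumann \cite{neumann}
that the rational group algebra of a bi-orderable group embeds into a division ring.
\end{proof}

Osajda \cite{osajdarf} constructed residually finite non-exact groups by
combining small cancellation with the theory of special cube complexes.
Our argument gives an explicit example.

\begin{cor}
There is a two-generator group which is residually a finite $3$-group
and does not coarsely embed into a Hilbert space.
\end{cor}
\begin{proof}
Let $n_j$ be the least power of $3$ with $n_j\geq40N_j$, and replace $X$ by
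$\prod_j\Z/n_j\Z$.
The interval $(-18N_j,18N_j)$ embeds into $\Z/n_j\Z$.
We regard $\rho_j$ as a function $\Z/n_j\Z\to\Z/n_{j+1}\Z$ supported there,
and define $s$ and $t$ by the same formulas.
The groups $G_n$ are now finite $3$-groups, so $\langle s,t\rangle$ is residually
a finite $3$-group.
Residues modulo $9$ still make sense, the sets $I_j$ embed into $\Z/n_j\Z$,
and the signs $\e_{yz}$ are unchanged.
The support of $\rho_j$ has a unique longest gap, so $\rho_j$ differs from all its
non-trivial translates, as required in Lemma~\ref{lem:rel}.
The rest of the proof of Theorem~\ref{thm} applies without change.
\end{proof}

\end{document}
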